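\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{globtheorem}{Theorem}
\newtheorem{globcorollary}[globtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb F}
\newcommand{\sfE}{\mathsf E}
\DeclareMathOperator*{\E}{\mathbb E}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\Dec}{\mathsf{Dec}}
\newcommand{\PEnc}{\mathsf{PEnc}}
\newcommand{\PDec}{\mathsf{PDec}}
\newcommand{\Pat}{\mathsf{Pat}}
\newcommand{\Rec}{\mathsf{Rec}}
\newcommand{\List}{\mathsf{List}}
\newcommand{\Tag}{\mathsf{Tag}}
\newcommand{\NM}{\mathsf{nmExt}}
\newcommand{\Honest}{\mathsf{Honest}}
\newcommand{\Forge}{\mathsf{Forge}}
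\newcommand{\aux}{\mathit{aux}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\poly}{\operatorname{poly}}

\title{Capacity-Achieving Codes for Poly-Size Channels\\ with Exponentially Small Error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Guruswami and Smith [JACM'16] studied binary codes, with no key or other setup, for channels that are circuits of size $n^c$ and flip at most $pn$ bits. Shaltiel and Silbak [STOC'24] gave explicit uniquely decodable codes of rate approaching $1-H(p)$ for every $p<1/4$, assuming that $\sfE$ is hard for exponential-size nondeterministic circuits. Their bound on the decoding error is inverse polynomial, as are the bounds for the earlier list-decodable and Monte Carlo constructions.

Under the same assumption, and at the same rate, we construct explicit uniquely decodable codes with error $2^{-\Omega(n)}$. This is optimal up to the constant in the exponent. For every $p<1/2$ we obtain the same error with lists of constant size.

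Black-box techniques cannot derive negligible distinguishing advantage from this assumption, so our analysis uses only multiplicative bounds on rare events. It has two main new parts: (1) a product lemma for generators with logarithmic seeds, which lets us hide the control information in a watermark spread over the whole codeword, and (2) keyless tags that small circuits can forge on a new high-entropy input only with exponentially small probability.
\end{abstract}

\section{Introduction}

\subsection{Background}

Over the binary symmetric channel with crossover probability $p$, one can have three things at once: rate arbitrarily close to $1-H(p)$, polynomial-time encoding and decoding, and exponentially small error. Against an unrestricted adversary who flips $pn$ bits, this rate is unattainable. Lipton \cite{Lip94} proposed an intermediate model, in which the adversary is computationally bounded. Guruswami and Smith \cite{GS16} studied it with no setup: the encoder tosses private coins, and shares nothing with the decoder.

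\begin{definition}[Channels and stochastic codes]
A \emph{$(p,s)$-channel} is a circuit $C:\zo^n\to\zo^n$ of size at most $s$ with $\dist(z,C(z))\le pn$ for every $z$. A \emph{stochastic code} of rate $k/n$ consists of a map $\Enc:\zo^k\times\zo^r\to\zo^n$ and a decoder $\Dec$. It has \emph{error $\delta$} against $(p,s)$-channels if, for every message $m$ and every such channel $C$,
\[
\Pr[\Dec(C(\Enc(m;U_r)))\ne m]\le\delta .
\]
In a \emph{list-decodable} code, $\Dec$ outputs a list and errs when the list omits $m$. A code is \emph{explicit} if $\Enc$ and $\Dec$ are uniform polynomial-time algorithms.
\end{definition}

The channel sees the whole codeword, and it may depend on the code and on the message. Randomized channels are covered by averaging over their coins.

\paragraph{The hardness assumption.}
Explicit codes of rate approaching $1-H(p)$ in this model imply circuit lower bounds \cite{SS24}, so the known constructions are conditional. The statement ``$\sfE$ is hard for exponential-size nondeterministic circuits'' means that some language in $\mathsf{DTIME}(2^{O(n)})$ needs nondeterministic circuits of size $2^{\Omega(n)}$ at all large lengths. This is the usual assumption for derandomizing Arthur--Merlin protocols.

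\paragraph{Previous work on codes for poly-size channels.}
Guruswami and Smith gave a Monte Carlo construction of list-decodable codes of rate approaching $1-H(p)$. They also showed that unique decoding at positive rate is impossible for $p>1/4$. Shaltiel and Silbak made list decoding explicit under a hardness assumption \cite{SS21}, obtained unique decoding by a Monte Carlo construction \cite{SS22}, and then achieved both together.

\begin{theorem}[\cite{SS24}]\label{thm:ss}
Suppose that $\sfE$ is hard for exponential-size nondeterministic circuits. For all constants $p<1/4$, $\eps>0$ and $c>1$, there are explicit stochastic codes of rate $1-H(p)-\eps$ with error $n^{-c}$ against $(p,n^c)$-channels.
\end{theorem}

In all four works the error bound is inverse polynomial, and lowering it raises the running time. The bound of Theorem~\ref{thm:ss} gives no guarantee for a sequence of $n^c$ transmissions. To our knowledge, negligible error was not known for efficient capacity-achieving codes in this model, even with list decoding.

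A separate line of work handles all polynomial-time channels with one code. It uses cryptographic assumptions, together with a secret key, a public key or a public random seed \cite{Lip94,MPSW10,LSW26}. Those results are incomparable to ours.

\subsection{Our Results}

\subsubsection{Unique decoding and list decoding}

Our main result recovers all three guarantees of the binary symmetric channel.

\begin{globtheorem}[unique decoding with exponentially small error]\label{thm:unique}
Suppose that $\sfE$ is hard for exponential-size nondeterministic circuits. For all constants $0<p<1/4$, $0<\eps<1-H(p)$ and $c>1$, there is a constant $\gamma>0$ and, for all large $n$, an explicit stochastic code of length $n$ and rate at least $1-H(p)-\eps$ with error $2^{-\gamma n}$ against $(p,n^c)$-channels.
\end{globtheorem}

The error is optimal up to the value of $\gamma$. Indeed, suppose that it were below $2^{-n}$. By a union bound over the channels $z\mapsto z\oplus e$, each message would have an encoding that survives every pattern of $pn$ errors. These encodings form a code of relative distance about $2p$. For small $\eps$, this contradicts the Elias--Bassalygo bound. Our $\gamma$ depends on $p,\eps,c$ and on the hard language, and we do not try to optimize it.

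With list decoding, we can handle every $p<1/2$.

\begin{globtheorem}[list decoding with exponentially small error]\label{thm:list}
Suppose that $\sfE$ is hard for exponential-size nondeterministic circuits. For all constants $0<p<1/2$, $0<\eps<1-H(p)$ and $c>1$, and all large $n$, there is an explicit list-decodable stochastic code of length $n$ and rate at least $1-H(p)-\eps$ with error $2^{-\Omega(n)}$ against $(p,n^c)$-channels. The list size depends only on $p$ and $\eps$.
\end{globtheorem}

\begin{table}[t]
\centering\small
\caption{Efficient codes of rate $1-H(p)-\eps$ for $(p,n^c)$-channels.}
\medskip
\begin{tabular}{|l|l|l|c|}
\hline
Reference & Construction & Decoding & Error\\ \hline
\cite{GS16} & Monte Carlo & list, $p<1/2$ & $1/\poly(n)$\\
\cite{SS21} & explicit, deterministic hardness & list, $p<1/2$ & $1/\poly(n)$\\
\cite{SS22} & Monte Carlo & unique, $p<1/4$ & $1/\poly(n)$\\
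\cite{SS24} & explicit, nondeterministic hardness & unique, $p<1/4$ & $1/\poly(n)$\\ \hline\hline
\textbf{Theorem \ref{thm:unique}} & explicit, nondeterministic hardness & unique, $p<1/4$ & $2^{-\Omega(n)}$\\
\textbf{Theorem \ref{thm:list}} & explicit, nondeterministic hardness & list, $p<1/2$ & $2^{-\Omega(n)}$\\ \hline
\end{tabular}
\end{table}

\subsubsection{Consequences of the small error}

Exponentially small error lets the code tolerate imperfect coins. It also lets the channel receive linearly many bits of advice from an unbounded helper who sees those coins.

\begin{globcorollary}[weak coins and leakage]\label{cor:leak}
The code of Theorem~\ref{thm:unique} has error at most $2^{-\gamma n/2}$ even if both of the following hold. Its $r$ coins come from any distribution of min-entropy at least $r-\gamma n/4$. The channel is selected, by an arbitrary function of the coins, from a fixed collection of $2^{\gamma n/4}$ many $(p,n^c)$-channels.
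\end{globcorollary}

If the error is averaged over messages, no coins are needed.

\begin{globcorollary}[deterministic encoding]\label{cor:det}
In the setting of Theorem~\ref{thm:unique}, there is an explicit code of the same rate with a deterministic encoder, such that every $(p,n^c)$-channel causes a decoding error on at most a $2^{-\Omega(n)}$ fraction of the messages.
\end{globcorollary}

\section{Overview of the Techniques}

The earlier analyses show that the channel cannot distinguish a codeword from a random string, and they add the distinguishing advantage to the decoding error. Black-box reductions cannot derive generators with negligible advantage from our assumption \cite{AASY16}. We therefore use \emph{multiplicative} generators \cite{AIKS16,Sha25,DS26}. These increase the probability of an event by at most a factor of two, plus a term that is exponentially small in the seed length.

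\subsection{Proof Overview for List Decoding}

We keep the control/payload architecture of \cite{GS16}. The payload is the message, encoded with a keyed code and hidden under a pseudorandom mask as in \cite{Lip94}. The key and the seed of the mask form the \emph{control string}, which must also reach the decoder.

In \cite{GS16}, the control string occupies a few secret blocks among $O(n/\log n)$ blocks. A channel guesses these with probability $2^{-O(n/\log n)}$, which is too large for us. We instead encode the control string as a pseudorandom pattern of length $n$, and replace each payload bit by the pattern bit with a small constant probability. The decoder never learns which bits were replaced. It detects the pattern by correlation, as in spread-spectrum watermarking \cite{CKLS97}.

To make detection efficient, each block of the pattern has its own seed of length $O(\log n)$. Each block is then only $1/\poly(n)$-pseudorandom. We prove a product lemma which says, roughly, that these failures behave independently. A small fraction of failed blocks costs a factor $2^{\eta n}$, which we can afford. A larger fraction has weight $n^{-\Omega(n/\log n)}=2^{-\Omega(n)}$.

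\subsection{Proof Overview for Unique Decoding}

Let $x$ consist of the message, the key and the mask seed. We add a nonce and a tag for $x$ to the control string, and the decoder discards candidates with wrong tags. Pruning a list with signatures is due to \cite{MPSW10}. Pruning it with hard-to-sample functions and non-malleability is due to \cite{SS22,SS24}.

Since $p<1/4$, any fixed wrong candidate is close to the received word with exponentially small probability. So a successful channel turns one valid tag into a valid tag on a different input $x'$ that has linear min-entropy. Our tag, with nonce $(\sigma,y)$, is
\[
\Tag(x,\sigma,y)=F(x)\oplus\NM\bigl(G(\sigma),(x,y)\bigr).
\]
Here $F$ is hard to sample on inputs of linear min-entropy, $\NM$ is a two-source non-malleable extractor, and $G$ is a multiplicative generator. The second term follows the template of Ball, Dachman-Soled and Loss \cite{BDL22}. It makes the given tag useless to the forger, who is then left with the task of predicting $F(x')$.

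We want to replace $G(\sigma)$ by a uniform string. But checking a forgery requires $G(\sigma')$ at the forger's seed $\sigma'$, and a test for $G$ cannot evaluate $G$. As in \cite{BDL22}, a prover supplies this value. We express the prover's success as a sum, over $\sigma'$, of a maximum, over the claimed value. Ball, Chattopadhyay, Gurumukhani, Shaltiel and Zhao \cite{BCGSZ26} show that small nondeterministic circuits can certify that such a sum of maxima is large.

The same paper gives a multiplicative analysis of the template of \cite{BDL22}, with slack $2^{-n^{\Omega(1)}}$, under hardness for $\Sigma_2$-circuits. That analysis compares two probabilities. We only need an upper bound on one, and for this nondeterministic hardness suffices.

\subsection{Organization}

Section~\ref{sec:prelim} states the known results that we use. Section~\ref{sec:scores} proves two lemmas on multiplicative generators. Section~\ref{sec:list} proves Theorem~\ref{thm:list}. Section~\ref{sec:tags} constructs the tags, and Section~\ref{sec:unique} proves Theorem~\ref{thm:unique} and its corollaries.

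\section{AI Use Statement}

The constructions, proofs and text of this paper were produced by an AI system.

\section{Preliminaries}\label{sec:prelim}

From here on we assume that $\sfE$ is hard for exponential-size nondeterministic circuits.

\paragraph{Notation.}
Logarithms are binary, $H$ is the binary entropy function, $\dist$ is Hamming distance, and $U_\ell$ is uniform on $\zo^\ell$. The \emph{correlation} of $v,w\in\zo^b$ is $\frac1b\sum_i(-1)^{v_i+w_i}$. Circuit size counts input and witness bits. The length $n$ is always large in terms of the constants.

We omit the rounding of lengths such as $\lambda n$. We also assume that $n$ is divisible by the two block lengths used below, one constant and one logarithmic. For other $n$, leave $O(\log n)$ coordinates unused and increase $p$ and $c$ slightly.

\subsection{Multiplicative generators}

\begin{theorem}[{\cite{Sha25,DS26}, as combined in \cite[Lemma 12.1]{BCGSZ26}}]\label{thm:prg}
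There is a constant $0<\alpha<1$ such that, whenever $\ell\ge(\log s)/\alpha$ and $\ell+M\le s$, there is a map $G:\zo^\ell\to\zo^M$, computable uniformly in time $\poly(s)$, such that every nondeterministic circuit $V$ of size $s$ satisfies
\[
\Pr_{u\gets U_\ell}[V(u,G(u))=1]\le2\Pr[V(U_{\ell+M})=1]+2^{-\alpha\ell}.
\]
\end{theorem}

We call $G$ a \emph{generator for size $s$}. Note that the test sees the seed. The cited lemma gives additive term $\delta$ with seed length $O(\log(1/\delta))$, for $2^{-\Omega(s)}\le\delta\le1/s$. To get the form above, take $\delta=2^{-\alpha\ell}$ and ignore surplus seed and output bits.

\subsection{Sums of maxima}

\begin{definition}[Score]
A \emph{score of size $s$} is a function
\[
S(u)=\sum_{y}\ \max_{v}\ \Pr_{\omega}[\Gamma(u,y,v,\omega)=1],
\]
where $\Gamma$ is a nondeterministic circuit of size at most $s$ and $\omega$ is uniform. The strings $y,v,\omega$ have fixed lengths, which may be zero.
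\end{definition}

The next statement rests on the set lower bound protocol of Goldwasser and Sipser \cite{GSi86}.

\begin{theorem}[{\cite[Lemma 8.1]{BCGSZ26}}]\label{thm:summax}
There is a constant $c_0$ with the following property. Let $S$ be a score of size $s\ge2$, and let $0<t\le2^{|y|}$ be a multiple of $2^{-s}$. Then some nondeterministic circuit of size $s^{c_0}$ accepts every $u$ with $S(u)\ge t$ and rejects every $u$ with $S(u)\le t/2$.
\end{theorem}

\subsection{Condensers and non-malleable extractors}

\begin{theorem}[\cite{BKSSW05,Raz05,Zuc07}]\label{thm:cond}
For all constants $0<\gamma,\eta<1$ there are a constant $t$, a length $\ell=\Theta(n)$ and polynomial-time maps $R_1,\dots,R_t:\zo^n\to\zo^\ell$ with the following property. For all sets $B_1,\dots,B_t\subseteq\zo^\ell$ of size at most $2^{(1-\eta)\ell}$, fewer than $2^{\gamma n}$ strings $x$ have $R_i(x)\in B_i$ for every $i$.
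\end{theorem}

The $R_i$ are the rows of a somewhere condenser from entropy rate $\gamma$ to rate $1-\eta/2$. If there were $2^{\gamma n}$ such strings, the uniform distribution on them would violate its guarantee.

\begin{theorem}[\cite{Li23}]\label{thm:nm}
There is a constant $0<\beta<1$ such that, for large $L$, $\log^2L\le k_0\le L$ and $q\le\beta k_0$, there is a polynomial-time map $\NM:\zo^L\times\zo^L\to\zo^q$ with the following property. Let $a$ be uniform, and let $w$ be independent of $a$ with min-entropy at least $k_0$. Let $f,g:\zo^L\to\zo^L$, where $g$ has no fixed points. Then
\[
\bigl(\NM(a,w),\NM(f(a),g(w))\bigr)\quad\text{and}\quad\bigl(U_q,\NM(f(a),g(w))\bigr)
\]
are within statistical distance $2^{-\beta k_0}$.
\end{theorem}

Li's theorem allows any entropy rate above $2/3$ in the first source. We need only a uniform first source.

\subsection{Coding theory tools}

\begin{theorem}[\cite{Sud97,GSu99}]\label{thm:rs}
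Given at most $P$ points of $\F_Q^2$ and $1\le d_0\le P$, there are $O(\sqrt{P/d_0})$ polynomials of degree at most $d_0$ that pass through at least $2\sqrt{d_0P}$ of the points. They can be listed in deterministic time $\poly(P,Q)$.
\end{theorem}

We use two more standard facts. For every rate below $1$, there are explicit binary codes that correct a positive constant fraction of worst-case errors \cite{Spi96}. Also, for arbitrarily large constants $\Delta$ that are powers of two, and every $N$, there is an explicit $\Delta$-regular bipartite multigraph with $N$ vertices on each side, whose normalized second singular value tends to $0$ as $\Delta$ grows. Such graphs come from powers of a fixed expander family \cite{HLW06}.

\section{Two lemmas on multiplicative generators}\label{sec:scores}

The first lemma passes from events to scores. Its additive term is proportional to the level at which the score is capped.

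\begin{lemma}[Transfer]\label{lem:transfer}
Let $G:\zo^\ell\to\zo^M$ be a generator for size $s^{c_0}$, and let $S$ be a score of size $s$ on $\ell+M$ bits. For every $\Lambda\ge0$,
\[
\E_u\min\{S(u,G(u)),\Lambda\}\le4\E S(U_{\ell+M})+2^{-\alpha\ell}\Lambda .
\]
\end{lemma}

\begin{proof}
Fix $t>0$, and round it up to a multiple $t'$ of $2^{-s}$. The values of $S$ are multiples of $2^{-s}$, so $S\ge t$ exactly when $S\ge t'$. Apply the guarantee of $G$ to the circuit of Theorem~\ref{thm:summax} with threshold $t'$. This gives
\[
\Pr_u[S(u,G(u))\ge t]\le2\Pr[S(U_{\ell+M})>t/2]+2^{-\alpha\ell}.
\]
(If $t'>2^{|y|}$, the left side is zero.) Now integrate over $0<t\le\Lambda$.
\end{proof}

The second lemma concerns many independent seeds.

\begin{lemma}[Product]\label{lem:product}
Let $G:\zo^d\to\zo^b$ be a generator for size $s^{c_0}$. Let $T$ be a circuit of size $s$ on $D$ blocks of $d+b$ bits, and let $\pi_T$ be its acceptance probability on uniform input. For independent uniform $u_1,\dots,u_D$ and every $t\ge0$,
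\[
\Pr\bigl[T\bigl((u_j,G(u_j))_{j\le D}\bigr)=1\bigr]\le5^D\bigl(2^{t(d+b)}\pi_T+2^{-\alpha dt}\bigr).
\]
\end{lemma}

\begin{proof}
Put $\delta=2^{-\alpha d}$. For $0\le i\le D$ and $J\subseteq\{i+1,\dots,D\}$, define
\[
P_{i,J}=\Pr\bigl[\exists (x_j)_{j\in J}:\ T(x_1,\dots,x_D)=1\bigr].
\]
Here $x_j=(u_j,G(u_j))$ for $j\le i$, and the other blocks outside $J$ are independent and uniform. We claim that for $i\ge1$,
\begin{equation}\label{eq:step}
P_{i,J}\le4P_{i-1,J}+\delta P_{i-1,J\cup\{i\}}.
\end{equation}
To see this, fix $x_1,\dots,x_{i-1}$. With probabilities taken over the uniform blocks, set
\[
S(x_i)=\Pr[\exists (x_j)_{j\in J}:T=1],\qquad\Lambda=\Pr[\exists (x_j)_{j\in J\cup\{i\}}:T=1].
\]
Then $S$ is a score of size $s$, whose circuit treats the blocks in $J$ as its witness. Also $S\le\Lambda$ everywhere. Apply Lemma~\ref{lem:transfer} and average over the fixed blocks to get \eqref{eq:step}.

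Iterating \eqref{eq:step} gives $P_{D,\emptyset}\le\sum_{J\subseteq[D]}4^{D-|J|}\delta^{|J|}P_{0,J}$. If $|J|\le t$, a union bound over the blocks in $J$ gives $P_{0,J}\le2^{t(d+b)}\pi_T$. If $|J|>t$, then $\delta^{|J|}P_{0,J}\le\delta^t$. Finally, $\sum_J4^{D-|J|}=5^D$.
\end{proof}

\section{Proof of the list decoding theorem}\label{sec:list}

We build a code for the payload and a code for the control string, and then superimpose them.

\subsection{The payload code}

The payload code needs to handle only errors that are independent of its key. It combines expander-based shuffling \cite{AEL95} with a small random family of inner codes \cite{Ahl78}.

\begin{lemma}\label{lem:payload}
For all constants $0<p<1/2$, $0<\eps<1-H(p)$ and $\lambda>0$, there are maps $\PEnc_\kappa:\zo^k\to\zo^n$ and $\PDec_\kappa:\zo^n\to\zo^k$, with $k\ge(1-H(p)-\eps)n$ and keys $\kappa\in\zo^{\lambda n}$, such that for every $m$ and every $e$ of weight at most $pn$,
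\[
\Pr_\kappa[\PDec_\kappa(\PEnc_\kappa(m)\oplus e)\ne m]\le2^{-\Omega(n)}.
\]
Both maps have running time and circuit size $O(n^{c_1})$, where $c_1$ does not depend on $\lambda$.
\end{lemma}

\begin{proof}
Choose $\eta>0$ with $p+\eta<1/2$ and $H(p+\eta)+2\eta\le H(p)+\eps/2$. Take an outer code of rate $1-\eps/2$ that corrects a $3\zeta$ fraction of errors, where $\zeta>0$. Let $\Delta$ be a large constant and $N=n/\Delta$. Take a $\Delta$-regular bipartite expander with normalized $N\times N$ adjacency matrix $A$ and second singular value $\lambda_2$.

\paragraph{Inner codes.}
Call a vector in $\zo^\Delta$ \emph{light} if its weight is at most $(p+\eta)\Delta$. Take a random parity-check matrix with $\lceil(H(p+\eta)+\eta)\Delta\rceil$ rows. A given light vector shares its syndrome with another light vector with probability at most $2^{-\eta\Delta}\le\zeta/2$. Sample $K$ such matrices, where $K$ is the least power of two above $2\Delta/\zeta^2$. By Hoeffding's inequality and a union bound over the light vectors, we get $K$ linear codes such that each light error is corrected by all but a $\zeta$ fraction of them. Passing to subcodes, they have a common rate of at least $1-H(p)-\eps/2$. This family has constant size.

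\paragraph{Construction.}
The key specifies an inner code for each right vertex and a cyclic shift for each left vertex. Its length is $N\log(\Delta K)$, which is at most $\lambda n$ for large $\Delta$. Encode $m$ with the outer code and split the result into $N$ equal parts. Encode part $j$ with the inner code of right vertex $j$, and write the result on the edges at $j$. Each left vertex then outputs the $\Delta$ bits on its edges, shifted cyclically. The decoder undoes the shifts and runs the inner and outer decoders. The rate is as claimed, and $\Delta$ affects the running time only by a constant factor.

\paragraph{Analysis.}
Let $f_i$ be the fraction of errors at left vertex $i$, and let $\bar f\le p$ be the average of the $f_i$. Let $Y_j$ be the fraction of errors at right vertex $j$ after the shifts are undone. Then $Y_j$ is a sum of independent terms, one for each $i$. The $i$th term lies in $[0,A_{ji}]$ and has mean $A_{ji}f_i$. Therefore
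\[
\frac1N\sum_j\E(Y_j-\bar f)^2\le\frac1N\sum_j\bigl((Af)_j-\bar f\bigr)^2+\frac1N\sum_{i,j}A_{ji}^2\le2\lambda_2^2+\frac1N .
\]
For large $\Delta$, the expected fraction of $j$ with $Y_j>p+\eta$ is thus at most $\zeta$. The inner codes are chosen independently of the shifts, so the expected number of inner decoding failures is at most $2\zeta N$. Each of the $2N$ independent parts of the key changes this number by at most $\Delta$. By McDiarmid's inequality, it exceeds $3\zeta N$ with probability at most $\exp(-\zeta^2N/\Delta^2)$. Otherwise the outer decoder succeeds.
\end{proof}

\subsection{The control code}

\begin{lemma}\label{lem:control}
For all constants $0<\theta<1$ and $c'>1$ there are a constant $0<\lambda<1$, a partition of $[n]$ into $D$ blocks of length $b=\Theta(\log n)$, and polynomial-time algorithms $\Pat$ and $\Rec$. The algorithm $\Pat$ maps $\xi\in\zo^{\lambda n}$ and coins $u$ to $\zo^n$, and the following hold.
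\begin{enumerate}
\item For every $z\in\zo^n$, $\Rec(z)$ is a list of $O(\theta^{-3})$ strings. It contains every $\xi$ such that, for some $u$, the words $\Pat(\xi;u)$ and $z$ have correlation at least $\theta$ on at least $\theta D$ blocks.
\item For every constant $\eta>0$ there is a constant $\eta'>0$ such that, for every $\xi$ and every circuit $T$ of size $n^{c'}$,
\[
\Pr_u[T(\Pat(\xi;u))=1]\le2^{\eta n}\Pr[T(U_n)=1]+2^{-\eta'n}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q=2^{\lceil\log n\rceil}$, and set
\[
s=n^{c'+1},\qquad d=\lceil c_0(c'+1)/\alpha\rceil\log Q,\qquad b=\lceil16/\theta^4\rceil(d+\log Q),\qquad D=n/b .
\]
Let $G_1:\zo^d\to\zo^b$ be a generator for size $s^{c_0}$.

\paragraph{Construction.}
Identify $\zo^b$ with $\F_{2^b}$, and let $\iota:\zo^d\times\F_Q\to\F_{2^b}$ be padding with zeros. For $g\in\F_{2^b}$, define
\[
\varphi(u,v)=G_1(u)\oplus g\cdot\iota(u,v).
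\]
For random $g$, the XOR of $\varphi$ at two distinct arguments is uniform. So their correlation exceeds $\theta^2/2$ with probability at most $e^{-\theta^4b/8}<2^{-2(d+\log Q)}$. Hence some $g$ makes all these correlations at most $\theta^2/2$. Since $2^b=\poly(n)$, we can find the first such $g$ by exhaustive search.

Let $d_0=\lfloor\theta^4D/8\rfloor$, and choose a constant $\lambda>0$ with $\lambda n\le d_0\log Q$. View $\xi$ as a polynomial over $\F_Q$ of degree at most $d_0$. Let $\xi_1,\dots,\xi_D$ be its values at $D$ fixed distinct points. For $u=(u_1,\dots,u_D)$, define
\[
\Pat(\xi;u)=\bigl(\varphi(u_1,\xi_1),\dots,\varphi(u_D,\xi_D)\bigr).
\]

\paragraph{Recovery.}
Suppose that, for $K$ pairs $(u,v)$, the word $\varphi(u,v)$ has correlation at least $\theta$ with a given block. Apply Cauchy--Schwarz to the sum of the corresponding $\pm1$ vectors. This gives $K^2\theta^2\le K+K^2\theta^2/2$, so $K\le2/\theta^2$. Thus exhaustive search over all blocks of $z$ yields at most $P=2D/\theta^2$ candidate points for the polynomial $\xi$. As $2\sqrt{d_0P}\le\theta D$, Theorem~\ref{thm:rs} gives the first item.

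\paragraph{Pseudorandomness.}
Fix $\xi$ and $T$. Consider the circuit that, on input $(u_j,a_j)_{j\le D}$, applies $T$ to the blocks $a_j\oplus g\cdot\iota(u_j,\xi_j)$. It has size at most $s$, and it accepts a uniform input with probability $\Pr[T(U_n)=1]$. Apply Lemma~\ref{lem:product} with $t=\eta D/3$. We have $5^D=2^{o(n)}$ and $t(d+b)\le2\eta n/3$. Also $\alpha dt=\alpha\eta(d/b)n/3$, and $d/b$ is a positive constant. The second item follows.
\end{proof}

\subsection{The construction}

Fix $p,\eps,c$ as in Theorem~\ref{thm:list}. We choose the components in the following order.
\begin{itemize}
\item \textbf{Watermark strength.} Let $\mu$ be a negative power of two such that $p'=p+2\mu$ satisfies $p'<1/2$ and $H(p')\le H(p)+\eps/2$. If $p<1/4$, also require $p'<1/4$. Set $\theta=\mu(1-2p)/4$.
\item \textbf{Control code.} Let $c_1$ be the exponent of Lemma~\ref{lem:payload} for $p'$ and $\eps/2$, and set $c'=\max\{c,c_1,2\}+1$. Apply Lemma~\ref{lem:control} with $\theta$ and $c'$. This fixes $\lambda$.
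\item \textbf{Payload code.} Apply Lemma~\ref{lem:payload} with $p'$, $\eps/2$ and key length $\lambda n/4$.
\item \textbf{Mask.} Let $G_2:\zo^{\lambda n/4}\to\zo^n$ be a generator for size $n^{c'+1}$.
\end{itemize}
A \emph{record} is a triple $x=(m,\kappa,\chi)$ of a message, a payload key and a seed for $G_2$. Its \emph{payload word} is
\[
W(x)=\PEnc_\kappa(m)\oplus G_2(\chi).
\]
The construction also carries an auxiliary string $\aux\in\zo^{\lambda n/2}$, which will hold the tag in Section~\ref{sec:unique}.

\begin{construction}\label{con:base}
To encode $m$, choose $\kappa$ and $\chi$ uniformly and set $x=(m,\kappa,\chi)$. Given $\aux$, let $\xi=(\kappa,\chi,\aux)$. Choose fresh coins $u$, and a set $I\subseteq[n]$ that contains each coordinate independently with probability $\mu$. Output the word $z$ that equals $\Pat(\xi;u)$ on $I$ and equals $W(x)$ elsewhere.

To decode $z'$, go over all $(\kappa',\chi',\aux')\in\Rec(z')$. Compute $m'=\PDec_{\kappa'}(z'\oplus G_2(\chi'))$ and set $x'=(m',\kappa',\chi')$. Include $(x',\aux')$ in the output $\List(z')$ if $\dist(W(x'),z')\le p'n$.
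\end{construction}

\subsection{Analysis of the construction}

\begin{lemma}\label{lem:base}
There is a constant $\gamma_0>0$ such that the following hold for every message $m$.
\begin{enumerate}
\item Let $\aux$ be an arbitrary randomized function of $x$. For every $(p,n^c)$-channel $C$,
\[
\Pr[(x,\aux)\notin\List(C(z))]\le2^{-\gamma_0n}.
\]
\item If $p<1/4$, then every fixed $w^*\in\zo^n$ satisfies $\Pr_x[\dist(W(x),w^*)\le2p'n]\le2^{-\gamma_0n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define a test $T(\pi,w,\kappa,I)$ as follows. Let $z$ equal $\pi$ on $I$ and $w$ elsewhere, and let $z'=C(z)$. The test accepts if any of the following holds:
\begin{enumerate}
\item[(a)] $|I|>2\mu n$;
\item[(b)] $\PDec_\kappa(\PEnc_\kappa(m)\oplus w\oplus z')\ne m$;
\item[(c)] $\pi$ and $z'$ have correlation at least $\theta$ on fewer than $\theta D$ blocks.
\end{enumerate}
It has size at most $n^{c'}$. Suppose that it rejects when $\pi=\Pat(\xi;u)$ and $w=W(x)$. Then $\xi\in\Rec(z')$, the payload decoder returns $m$, and $\dist(W(x),z')\le p'n$. So $(x,\aux)\in\List(z')$. We bound the acceptance probability in three steps.

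\paragraph{Step 1: uniform pattern and uniform payload word.}
Let $\pi$ and $w$ be uniform, and independent of each other and of $(\kappa,I)$. Event (a) has probability $2^{-\Omega(n)}$. The pair $(I,w\oplus z')$ is independent of $\kappa$, and $w\oplus z'$ has weight at most $p'n$ unless (a) holds. So by Lemma~\ref{lem:payload}, event (b) has probability $2^{-\Omega(n)}$.

For (c), note that $\pi\oplus z$ is independent of $z$. Its coordinates are independent, and each is $0$ with probability $(1+\mu)/2$. Fix $z$, and let $p_j$ be the fraction of block $j$ that $C$ flips. The correlations of $\pi$ with $z'$ on different blocks are then independent, and the $j$th has mean $\mu(1-2p_j)$.

The numbers $1-2p_j$ are at most $1$, and their average is at least $1-2p$. So at least $(1-2p)D/2\ge2\theta D$ of them are at least $(1-2p)/2$. On each such block the mean correlation is at least $2\theta$. By Hoeffding's inequality, the correlation there is below $\theta$ with probability at most $e^{-\theta^2b/2}$. Event (c) requires this on at least $\theta D$ of these blocks. It therefore has probability at most $2^De^{-\theta^3n/2}=2^{-\Omega(n)}$.

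\paragraph{Step 2: the real payload word.}
Keep $\pi$ uniform and set $w=W(x)$. For each fixed $(\pi,\kappa,I)$, apply the guarantee of $G_2$ to the circuit $a\mapsto T(\pi,\PEnc_\kappa(m)\oplus a,\kappa,I)$. After averaging, the acceptance probability is at most twice that of Step 1, plus $2^{-\alpha\lambda n/4}$. This is at most $2^{-\gamma_1n}$ for a constant $\gamma_1>0$.

\paragraph{Step 3: the real pattern.}
Fix $(x,\aux,I)$. This fixes $\xi$, and we hardwire $W(x)$ into the test. Apply the second item of Lemma~\ref{lem:control} with $\eta=\gamma_1/2$. The acceptance probability on a uniform pattern does not depend on $\aux$, and its average over $(x,I)$ was bounded in Step 2. So the real acceptance probability is at most $2^{-\gamma_1n/2}+2^{-\eta'n}$. This proves the first item.

\medskip
For the second item, fix $\kappa$. The event says that $G_2(\chi)$ lies in a fixed Hamming ball of radius $2p'n$, and $2p'<1/2$. Its probability is at most $2\cdot2^{-(1-H(2p'))n}+2^{-\alpha\lambda n/4}$.
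\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
Use Construction~\ref{con:base} with $\aux$ equal to zero, and output the messages in $\List(z')$. The rate is at least $1-H(p')-\eps/2\ge1-H(p)-\eps$. The list has size $O(\theta^{-3})$, and Lemma~\ref{lem:base} bounds the error.
\end{proof}

\section{Keyless tags with exponentially small forgery probability}\label{sec:tags}

A tag function takes an input $x$ and a public nonce $\nu$. The forger sees one valid tag, along with all the randomness used to produce it.

\begin{definition}[Spread forger]
A \emph{forger of size $s$} is a pair $(X,A)$ of circuits of size at most $s$. The circuit $X$ maps coins $\rho$ to $\zo^n$. The circuit $A(\rho,\nu,\tau)$ outputs either $\bot$ or a triple $(x',\nu',\tau')$ with $x'\ne X(\rho)$. The forger is \emph{$\gamma$-spread} if, for all fixed $x^*,\nu,\tau$,
\[
\Pr_\rho[A(\rho,\nu,\tau)\text{ outputs a triple with }x'=x^*]\le2^{-\gamma n}.
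\]
\end{definition}

Some such condition is necessary, because a forger can have a valid triple hardwired.

\begin{theorem}\label{thm:tag}
For all constants $0<\gamma,\lambda<1$ and $c>1$, there is a polynomial-time function $\Tag(x,\nu)$, for $x\in\zo^n$, whose nonce and output have total length at most $\lambda n$, with the following property. Let $(X,A)$ be a $\gamma$-spread forger of size $n^c$. For uniform $\rho$ and $\nu$,
\[
\Pr\bigl[A\bigl(\rho,\nu,\Tag(X(\rho),\nu)\bigr)\text{ outputs }(x',\nu',\tau')\text{ with }\tau'=\Tag(x',\nu')\bigr]\le2^{-\Omega(n)}.
\]
\end{theorem}

\subsection{Tools}

The first tool is a function that is hard to sample, in the sense of \cite{SS24}, with a multiplicative guarantee. The proof adapts the passage from multiplicative generators to extractors in \cite{Sha25}. It will matter that the additive term does not depend on the output length.

\begin{lemma}\label{lem:hts}
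For every constant $0<\gamma<1$ there are constants $t\in\mathbb N$ and $\gamma_F>0$ such that, for every constant $c'>1$ and every $1\le q_0\le n$, there is a polynomial-time map $F:\zo^n\to\zo^{tq_0}$ with the following property. Suppose that a circuit of size $n^{c'}$, on uniform input, outputs either $\bot$ or a pair $(x',v)$, and that $\Pr[x'=x^*]\le2^{-\gamma n}$ for every $x^*$. Then
\[
\Pr[v=F(x')]\le4t\,2^{-q_0}\Pr[\text{the output is not }\bot]+2^{-\gamma_Fn}.
\]
Events that mention $x'$ or $v$ are false when the output is $\bot$.
\end{lemma}

\begin{proof}
Take $R_1,\dots,R_t:\zo^n\to\zo^\ell$ from Theorem~\ref{thm:cond}, with parameters $\gamma/2$ and $\alpha/2$. Let $G_3:\zo^\ell\to\zo^{q_0}$ be a generator for a large enough polynomial size. Define
\[
F(x)=\bigl(G_3(R_1(x)),\dots,G_3(R_t(x))\bigr).
\]
Set $\Lambda=2^{-(1-\alpha/2)\ell}$ and $B_i=\{u:\Pr[R_i(x')=u]>\Lambda\}$. Then $|B_i|\le1/\Lambda$. So the probability that $R_i(x')\in B_i$ for all $i$ is at most $2^{\gamma n/2}\cdot2^{-\gamma n}$.

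Write $v=(v_1,\dots,v_t)$, and define $S_i(u,a)=\Pr[R_i(x')=u,\ v_i=a]$. This is a score of polynomial size that does not involve $G_3$. For $u\notin B_i$ it is at most $\Lambda$. By Lemma~\ref{lem:transfer},
\begin{align*}
\Pr[R_i(x')\notin B_i,\ v=F(x')]
&\le\sum_u\min\{S_i(u,G_3(u)),\Lambda\}\\
&\le2^\ell\Bigl(4\E_{u,a}S_i(u,a)+2^{-\alpha\ell}\Lambda\Bigr)\\
&=4\cdot2^{-q_0}\Pr[\text{the output is not }\bot]+2^{-\alpha\ell/2}.
\end{align*}
Sum over $i$, and choose $\gamma_F$ so that $2^{-\gamma n/2}+t2^{-\alpha\ell/2}\le2^{-\gamma_Fn}$.
\end{proof}

The second tool is a pointwise form of non-malleability. Its proof is the usual argument that two-source extractors are strong.

\begin{lemma}\label{lem:pointwise}
Let $\NM$ be as in Theorem~\ref{thm:nm}. For every $f:\zo^L\to\zo^L$ there is a set $B_f\subseteq\zo^L$ of size at most $2^{k_0+2q}$ such that, for all $w\notin B_f$, all $w'\ne w$ and all $v,v'\in\zo^q$,
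\[
\Pr_a[\NM(a,w)=v,\ \NM(f(a),w')=v']\le2^{-q}\Pr_a[\NM(f(a),w')=v']+2^{-\beta k_0}.
\]
\end{lemma}

\begin{proof}
Fix $v,v'$. Suppose that $2^{k_0}$ strings $w$ each violate the inequality, for some $w'=g(w)\ne w$. Extend $g$ to all strings without fixed points. Averaging over these $w$ contradicts Theorem~\ref{thm:nm} at the outcome $(v,v')$. So there are fewer than $2^{k_0}$ such strings. Take the union over the $2^{2q}$ pairs $(v,v')$.
\end{proof}

\subsection{The construction}

Let $t$ and $\gamma_F$ be the constants of Lemma~\ref{lem:hts} for $\gamma$. Set $k_0=\lambda n/4$ and $L=n+2k_0$. Let $q=tq_0$ be the largest multiple of $t$ with
\begin{equation}\label{eq:q}
q\le\min\{\gamma_Fn/2,\ \beta k_0/8\}.
\end{equation}
Both $q$ and $q_0$ are $\Theta(n)$. We choose the components in the following order.
\begin{itemize}
\item Take $\NM:\zo^L\times\zo^L\to\zo^q$ from Theorem~\ref{thm:nm}, for min-entropy $k_0$.
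\item Take $F:\zo^n\to\zo^q$ from Lemma~\ref{lem:hts}, for circuits large enough to run a forger of size $n^c$ and $\NM$.
\item Let $s$ be a polynomial large enough for a circuit that runs the forger once, runs $F$ and $\NM$ twice each, and compares the results. Take a generator $G_4:\zo^q\to\zo^L$ for size $s^{c_0}$.
\end{itemize}
The nonce is $\nu=(\sigma,y)$, with \emph{seed} $\sigma\in\zo^q$ and $y\in\zo^{2k_0}$. Define
\[
\boxed{\Tag(x,(\sigma,y))=F(x)\oplus\NM\bigl(G_4(\sigma),(x,y)\bigr).}
\]
The nonce and the tag have total length $2k_0+2q\le\lambda n$.

\subsection{Analysis of the construction}

\begin{proof}[Proof of Theorem~\ref{thm:tag}]
Let $P$ be the forger's success probability. We study an experiment in which the forger gets a \emph{uniform} tag. Let $\omega=(\rho,y,\tau)$ be uniform, and put
\[
w=(X(\rho),y),\qquad v=\tau\oplus F(X(\rho)).
\]
Given $\sigma$, run $A(\rho,(\sigma,y),\tau)$. If it outputs $(x',(\sigma',y'),\tau')$, we call $\sigma'$ the \emph{output seed}, and put
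\[
w'=(x',y'),\qquad v'=\tau'\oplus F(x').
\]
Note that $w'\ne w$, since $x'\ne X(\rho)$. For $a,a'\in\zo^L$, define two events over $\omega$:
\begin{itemize}
\item $\Honest(a)$ holds if $\NM(a,w)=v$.
\item $\Forge(\sigma,\sigma',a')$ holds if $A$ outputs a triple, the output seed is $\sigma'$, and $\NM(a',w')=v'$.
\end{itemize}
For fixed $\rho,y,a$, exactly one $\tau$ satisfies $\Honest(a)$. When $a=G_4(\sigma)$, this $\tau$ is the true tag. Hence
\begin{equation}\label{eq:P}
P=2^q\E_\sigma\sum_{\sigma'}\Pr_\omega\bigl[\Honest(G_4(\sigma))\wedge\Forge(\sigma,\sigma',G_4(\sigma'))\bigr].
\end{equation}

\paragraph{Step 1: removing the generator.}
Define
\[
S(\sigma,a)=\sum_{\sigma'}\max_{a'}\Pr_\omega\bigl[\Honest(a)\wedge\Forge(\sigma,\sigma',a')\bigr].
\]
This is a score of size $s$, since neither event involves $G_4$. The term for $\sigma'$ is at most the probability that $\Honest(a)$ holds and the output seed is $\sigma'$. So $S(\sigma,a)\le\Pr[\Honest(a)]=2^{-q}$. By \eqref{eq:P}, and Lemma~\ref{lem:transfer} with $\Lambda=2^{-q}$,
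\begin{equation}\label{eq:one}
P\le2^q\E_\sigma S(\sigma,G_4(\sigma))\le4\cdot2^q\E_{\sigma,a}S(\sigma,a)+2^{-\alpha q}.
\end{equation}

\paragraph{Step 2: removing the honest tag.}
Set $M(\sigma,\sigma')=\max_{a'}\Pr_\omega[\Forge(\sigma,\sigma',a')]$. Fix $\sigma$ and $\sigma'$, and let $f(a)$ attain the maximum in the corresponding term of $S(\sigma,a)$. The function $f$ does not depend on $\omega$. Since $y$ is uniform and independent of $\rho$, the string $w$ has min-entropy at least $2k_0$. So it lies in $B_f$ with probability at most $2^{2q-k_0}$.

For each $\omega$ with output seed $\sigma'$ and $w\notin B_f$, the strings $w,w',v,v'$ are fixed, and Lemma~\ref{lem:pointwise} applies. Averaging over $\omega$,
\[
\Pr_{a,\omega}\bigl[\Honest(a)\wedge\Forge(\sigma,\sigma',f(a))\bigr]
\le2^{-q}\E_a\Pr_\omega[\Forge(\sigma,\sigma',f(a))]+2^{-\beta k_0}+2^{2q-k_0}.
\]
The expectation on the right is at most $M(\sigma,\sigma')$. Summing over the $2^q$ values of $\sigma'$ gives
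\begin{equation}\label{eq:two}
2^q\E_aS(\sigma,a)\le\sum_{\sigma'}M(\sigma,\sigma')+2^{2q-\beta k_0}+2^{4q-k_0}.
\end{equation}

\paragraph{Step 3: using the hardness of $F$.}
Fix $\sigma,\sigma',a'$, and consider the following sampler. It draws $\omega$ and runs $A$. If the output seed is $\sigma'$, it outputs the pair
\[
\bigl(x',\ \tau'\oplus\NM(a',w')\bigr).
\]
Otherwise it outputs $\bot$. This sampler evaluates neither $F$ nor $G_4$. Because the forger is $\gamma$-spread, it meets the hypothesis of Lemma~\ref{lem:hts}. The second entry of its output equals $F(x')$ exactly when $\Forge(\sigma,\sigma',a')$ holds. So
\[
M(\sigma,\sigma')\le4t\,2^{-q_0}\Pr_\omega[\text{the output seed is }\sigma']+2^{-\gamma_Fn}.
\]
For fixed $\sigma$, the events on the right are disjoint for different $\sigma'$. Therefore
\begin{equation}\label{eq:three}
\sum_{\sigma'}M(\sigma,\sigma')\le4t\,2^{-q_0}+2^{q-\gamma_Fn}.
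\end{equation}

\paragraph{Conclusion.}
Combining \eqref{eq:one}, \eqref{eq:two} and \eqref{eq:three},
\[
P\le16t\,2^{-q_0}+4\bigl(2^{q-\gamma_Fn}+2^{2q-\beta k_0}+2^{4q-k_0}\bigr)+2^{-\alpha q}.
\]
By \eqref{eq:q}, and since $q_0=\Theta(n)$, every term is $2^{-\Omega(n)}$.
\end{proof}

\section{Proof of the unique decoding theorem}\label{sec:unique}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Fix Construction~\ref{con:base} for $p,\eps,c$, with its constants $\lambda$ and $\gamma_0<1$. Its encoder and decoder treat $\aux$ as an arbitrary string, so their sizes are fixed before we choose the tag function.

\paragraph{Construction.}
Pad records to length $2n$. Apply Theorem~\ref{thm:tag} at input length $2n$, with constants $\gamma_0/2$ and $\lambda/4$. Choose the size bound so that a forger can run the encoder of Construction~\ref{con:base}, a $(p,n^c)$-channel, $\List$ and $W$. The nonce and the tag then fit in the $\lambda n/2$ bits of $\aux$.

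To encode $m$, choose the record $x$ as before and choose a uniform nonce $\nu$. Run Construction~\ref{con:base} with $\aux=(\nu,\Tag(x,\nu))$, padded with zeros. To decode $z'$, find the first entry $(x',(\nu',\tau'))$ of $\List(z')$ with $\tau'=\Tag(x',\nu')$, ignoring the padding. Output the message in $x'$, or fail if there is no such entry. The code is explicit, and its rate is at least $1-H(p)-\eps$.

\paragraph{Analysis.}
Fix $m$ and a $(p,n^c)$-channel $C$. Let $\rho$ consist of $\kappa,\chi,u$ and the coins that select $I$, and let $X(\rho)=x$. For each position $i$ in the list, define $A_i(\rho,\nu,\tau)$ as follows. It computes the codeword $z$ with $\aux=(\nu,\tau)$, and takes the $i$th entry $(x',(\nu',\tau'))$ of $\List(C(z))$. It outputs $(x',\nu',\tau')$ if this entry exists and
\[
x'\ne x\qquad\text{and}\qquad\dist(W(x),W(x'))\le2p'n.
\]
Otherwise it outputs $\bot$.

Whatever $\nu$ and $\tau$ are, $A_i$ can output a given $x^*$ only if $\dist(W(x),W(x^*))\le2p'n$. By the second item of Lemma~\ref{lem:base}, this has probability at most $2^{-\gamma_0n}$. So $(X,A_i)$ is a $(\gamma_0/2)$-spread forger at input length $2n$. By Theorem~\ref{thm:tag}, it succeeds with probability $2^{-\Omega(n)}$.

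By the first item of Lemma~\ref{lem:base}, the true pair $(x,\aux)$ is in the list except with probability $2^{-\gamma_0n}$. Suppose that it is there and that the decoder still errs. Then some entry with $x'\ne x$ has a valid tag. Both $W(x)$ and $W(x')$ are within distance $p'n$ of $C(z)$, so they are within distance $2p'n$ of each other. Thus some $A_i$ succeeds. The list has constant size, so the total error is $2^{-\Omega(n)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:leak}]
Fix $m$. By a union bound, the coin strings on which some channel in the collection causes an error have density at most $2^{-3\gamma n/4}$. A distribution of min-entropy at least $r-\gamma n/4$ gives this set probability at most $2^{-\gamma n/2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:det}]
Let $G_5:\zo^k\to\zo^r$ be a generator for a size large enough to run $\Enc$, a $(p,n^c)$-channel and $\Dec$. Encode $m$ as $\Enc(m;G_5(m))$, and keep the same decoder. Apply Theorem~\ref{thm:prg} to the circuit that accepts $(m,a)$ when $\Dec(C(\Enc(m;a)))\ne m$. The fraction of messages decoded incorrectly is at most $2\cdot2^{-\gamma n}+2^{-\alpha k}$, and $k=\Omega(n)$.
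\end{proof}

\end{document}
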